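\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\rbar}{\overline{r}}
\newcommand{\epsbar}{\overline{\varepsilon}}
\newcommand{\Qpbar}{\overline{\Q}_p}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\WD}{WD}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\gr}{gr}
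\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ur}{ur}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Serre weights for $\GL_n$: the ramified case]{Serre weights for $n$-dimensional mod $p$ representations: the ramified case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Serre weights of an automorphic $n$-dimensional mod $p$ Galois representation on a definite unitary group, when $p$ has ramification index $e$. We make no genericity assumption on the representation or on the weight. If the representation is tame at $p$, we prove the $n$-dimensional analogue of Schein's recipe up to changing $e$ by a constant $C$ depending only on $n$, and we determine the weights exactly once $e\ge 2p/n+C$. For wildly ramified representations we prove a similar result, in terms of lattices in the \'etale $\varphi$-module, provided that the ramification breaks are at most $e-C\lceil e/p\rceil$.
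\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Fix a prime $p$. The weight part of Serre's conjecture asks for the set of weights in which a mod $p$ Galois representation is modular, in terms of its restrictions to the decomposition groups at $p$. For Hilbert modular forms an answer was proposed in \cite{BDJ} when $p$ is unramified, and by Schein \cite{Sch} for tame representations when $p$ ramifies. Gee and Savitt \cite{GS} proved most of Schein's conjecture when $p$ is totally ramified. Under Taylor--Wiles hypotheses, and for odd $p$, the two-dimensional problem was then settled in \cite{GLS}, \cite{GK} and \cite{New}.

In dimension $n$ there are conjectures of Herzig \cite{Her} and of Gee, Herzig and Savitt \cite{GHS}. Le, Le Hung, Levin and Morra \cite{LLHLM1} proved Herzig's conjecture for unitary groups when $p$ is unramified and the local representation is tame and sufficiently generic. When $p$ ramifies, they proved weight elimination and the modularity of the extremal weights \cite{LLHLM2}, under a genericity hypothesis which can only hold if $p$ is large compared with the ramification index.

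Less is known without genericity. The results of \cite{BLGG} show that some constituent of a Weyl module is modular, but in general do not say which. Bhatt, Gee and Kisin \cite{BGK} prove weight elimination when $p$ is unramified. For $n=3$, Bartlett, Le Hung and Levin \cite{BLHL} characterise the weights by means of Breuil--M\'ezard cycles, which remain to be computed when $p$ ramifies.

In this paper we determine the weights up to a thin boundary layer, for every $n$ and with no genericity. Let $K/\Q_p$ have ramification index $e$ and residue degree $f$, and let $\rhobar:G_K\to\GL_n(\overline{\F}_p)$ be the local representation. For simplicity suppose that there is only one place above $p$, and write $W$ for the set of modular weights. Let $\Delta(e,e)\subset\R^n$ be the convex hull of the permutations of $(0,e,\dots,(n-1)e)$, and let $\Delta(e,h)$ be its dilation by $h/e$ about its centre. We let $W_h(\rhobar)$ be the set of Serre weights whose highest weight $\lambda=(\lambda_j)_{j\in\Z/f\Z}$ has the following property: the \'etale $\varphi$-module of $\rhobar$ has Frobenius matrices $B_ju^{\lambda_j}$, where the valuations of the elementary divisors of each $B_j$ form a point of $\Delta(e,h)$. We show that there is a constant $C$, depending only on $n$, such that
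\[
W_{e-\delta}(\rhobar)\subset W\subset W_{e+4n}(\rhobar),\qquad \delta=C\lceil e/p\rceil .
\]
The second inclusion holds for every $\rhobar$. The first holds whenever the upper ramification breaks of $\rhobar$ are at most $e-\delta$.

If $\rhobar$ is tame we can say more. Let $W^?_h(\rhobar)$ be the set of weights $\lambda$ such that $\rhobar|_{I_K}\cong\tau(w,\lambda+\nu)$ for some $w\in S_n^f$ and some lattice points $\nu_j\in\Delta(e,h)$; the notation is recalled in section \ref{sec:tame}. For $n=2$ and $f=1$, Schein's recipe is this one with $\nu=(x,e-x)$ and $1\le x\le e$, up to duality. We prove that
\[
W^?_{e-C}(\rhobar)\subset W\subset W^?_{e+C}(\rhobar).
\]
So for fixed $n$ and $f$ the undecided $\nu$ make up a proportion $O(1/e)$ of the total, uniformly in $p$ and $\rhobar$. If $e\ge 2p/n+C$ then $W$ consists of all the weights with the correct central character, and this threshold is optimal up to the value of $C$.

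Our global hypotheses are listed in section \ref{sec:notation}. The main ones are that the global representation is irreducible over $F(\zeta_p)$, that it has a potentially diagonalizable automorphic lift, and that $[F(\zeta_p):F]$ is larger than a constant depending only on $n$. They come from the lifting theorems of \cite{BLGGT} and \cite{FKP}.

The upper bound for $W$ is a routine consequence of the theory of Breuil--Kisin modules with descent data. For the lower bound we begin, as in \cite{GS}, with lifts of tame principal series type. Such a lift shows that some constituent of a principal series is modular, and the difficulty is to single out one constituent. Weight cycling does this when $n=2$. We use instead the observation that the desired constituent is modular if the slopes of the lift are very close to ordinary. For exactly ordinary lifts this is familiar from \cite{GG}. Two further steps produce such lifts.

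First we show that $\rhobar$ is a limit of ordinary representations of the given weight in the Emerton--Gee stack \cite{EG}. This is a problem about lattices on which a connection has a pole of bounded order. These form a deformed affine Springer fibre, as in \cite{LLHLM1}, and the cell decompositions that we use go back to \cite{KL}. In the generic tame setting the corresponding input is a theorem of Boixeda Alvarez \cite{BA}. We allow resonant connections and arbitrary lattices, and we argue by counting dimensions. To pass from $\varphi$-modules to $G_K$-representations we use a variant of the canonical actions of \cite{CaL} and \cite[\S4.5]{EG}, together with Deligne's comparison of close local fields \cite{Del}.

Second, we show that every limit of ordinary representations has potentially diagonalizable lifts whose slopes are arbitrarily close to ordinary. This holds for all $K$ and all $\rhobar$. Following Kisin's strategy \cite{Kis09} we make $\rhobar$ trivial and move inside a variety of lattices, using torus fixed points as in \cite{BLHL}. Near the ordinary locus we only need the normality of a Schubert variety in characteristic $p$, and the comparison is with symmetric powers of Barsotti--Tate representations.

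We stress that we do not prove the full conjecture. Our arguments use some room between $h$ and $e$, and say nothing about the weights in the boundary layer. In particular the two lower bounds above are empty when $e$ is small. We have not tried to optimise $C$.

The paper is organised as follows. Section \ref{sec:notation} sets up notation. Section \ref{sec:lifts} relates Serre weights to tame lifts and their slopes. Section \ref{sec:necessary} proves the upper bound and treats the combinatorics of the tame case. The two steps just described are carried out in sections \ref{sec:limits} and \ref{sec:local}, and we deduce the main theorems in section \ref{sec:main}.

\section{Notation and assumptions}\label{sec:notation}
Fix $n\ge2$ and an odd prime $p$, and put $N=n(n-1)/2$. The constants implied by $O(\cdot)$ depend only on $n$. Write $\F=\overline{\F}_p$. Our varieties and families over $\F$ are defined over finite subfields, and $\F((u))$ denotes the union of the fields $\F'((u))$ with $\F'\subset\F$ finite. We let $\OO$, with uniformiser $\varpi$, be the ring of integers of a sufficiently large finite extension of $\Q_p$. A tilde denotes a Teichm\"uller lift. The cyclotomic character $\varepsilon$ has Hodge--Tate weight $-1$, and $\Art$ takes uniformisers to geometric Frobenius elements.

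Put $[i]=\{1,\dots,i\}$. For $I\subset[n]$ and $x\in\R^n$, write $x_I=\sum_{i\in I}x_i$ and $\langle I\rangle=|I|(n-|I|)$. Put $\mathbf 1=(1,\dots,1)$, $\eta=(0,1,\dots,n-1)$ and $\eta_0=\eta-\frac{n-1}2\mathbf 1$. The convex hull of the permutations of $\eta_0$ is
\[
\Pi=\{x\in\R^n: x_{[n]}=0,\ x_I\ge-\langle I\rangle/2\text{ for all }I\}.
\]
We set $\Delta(e_0,h)=\frac{e_0(n-1)}2\mathbf 1+h\Pi$, which we take to be empty if $h<0$. The \emph{exponents} of an invertible matrix $B$ of Laurent series are the valuations of its elementary divisors. They lie in $\Delta(e_0,h)$ if and only if $\val\det B=e_0N$ and every $i\times i$ minor has valuation at least $ie_0(n-1)/2-hi(n-i)/2$. We write $u^x=\diag(u^{x_1},\dots,u^{x_n})$.

Let $K/\Q_p$ be finite, with ramification index $e$, uniformiser $\varpi_K$, and residue field $k$ of order $q=p^f$. Label the embeddings $\kappa_j:k\to\F$ by $j\in\Z/f\Z$ so that $\kappa_j^p=\kappa_{j-1}$, and let $\omega_j=\kappa_j\circ\Art^{-1}:I_K\to\F^\times$. For $m\in\Z^f$ put $\omega(m)=\prod_j\omega_j^{-m_j}$. Thus $\epsbar^{-1}|_{I_K}=\omega(e,\dots,e)$.

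Let $\mathbf C$ be the completion of $\overline K$. Let $u\in \mathbf C^\flat$ be given by a compatible system of $p$-power roots of $\varpi_K$, and let $G_\infty\subset G_K$ be the subgroup fixing these roots. It is the absolute Galois group of $k((u))$. We normalise $\val(u)=1$, so that $\OO_{\mathbf C^\flat}/u^e=\OO_{\mathbf C}/p$.

For $\rhobar:G_K\to\GL_n(\F)$ put $M(\rhobar)=(\rhobar\otimes_{\F_p}k((u))^{\rm sep})^{G_\infty}$. This is the direct sum of $\F((u))$-vector spaces $M_j$ on which $k$ acts by $\kappa_j$. Bases $\be_j$ of the $M_j$ give \emph{Frobenius matrices} $A_j$, defined by $\varphi(\be_{j-1})=\be_jA_j$. A character whose Frobenius matrices have valuations $m_j$ is equal to $\omega(m)$ on inertia. We say that $\rhobar$ has \emph{ramification at most $r$} if the upper numbering groups $G_K^t$ act trivially for all $t>r$.

The Serre weights of $\GL_n(k)$ are the representations $\sigma_\lambda=\bigotimes_jL(\lambda_j)\circ\kappa_j$. Here $L(\lambda_j)$ is the irreducible algebraic representation of highest weight $\lambda_j$, and $0\le\lambda_{j,i}-\lambda_{j,i+1}\le p-1$. We may and do assume that $0\le\lambda_{j,n}\le p-1$. We call $a\in(\Z^n)^f$ \emph{bounded} if its entries lie in $[0,np]$, so that $\lambda$ is bounded.

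\begin{defn}
We say that $\rhobar$ has a \emph{model of weight $a$ in $\Delta(e_0,h)$} if it has Frobenius matrices $B_ju^{a_j}$ such that the exponents of each $B_j$ lie in $\Delta(e_0,h)$. We let $W_h(\rhobar)$ be the set of $\sigma_\lambda$ such that $\rhobar$ has a model of weight $\lambda$ in $\Delta(e,h)$.
\end{defn}

The existence of a model is unaffected by applying the same permutation to all of the $a_j$. For bounded $a$ put
\begin{equation}\label{eq:z}
z_j=-\frac1{q-1}\sum_{l=0}^{f-1}p^la_{j-l}\in[-2n,0]^n .
\end{equation}
Then $z_j-pz_{j-1}=a_j$. So if the Frobenius matrices in the bases $\be_j$ are $B_ju^{a_j}$, then in the bases $\be_ju^{z_j}$ over $\F((u^{1/(q-1)}))$ they are $u^{-z_j}B_ju^{z_j}$. Conjugation by $u^{\pm z_j}$ takes matrices with exponents in $\Delta(e_0,h)$ to matrices with exponents in $\Delta(e_0,h+4n)$.

Our global setting is that of \cite[\S2]{BLGG}. Let $F$ be an imaginary CM field such that $F/F^+$ is unramified at all finite places and split above $p$. If $n$ is even, assume that $n[F^+:\Q]/2$ is even. Let $G/F^+$ be a unitary group of rank $n$ which splits over $F$, is compact at infinity, and is quasi-split at all finite places. For each $v|p$ choose a place of $F$ above $v$, and let $K_v$ be the completion there. Then $G(F_v^+)\cong\GL_n(K_v)$, and we put $U_p=\prod_{v|p}\GL_n(\OO_{K_v})$.

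We use compact open subgroups $U^p\subset G(\A_{F^+}^{p,\infty})$ which are sufficiently small and are hyperspecial at the inert places. If $J\subset U_p$ is open and $V$ is a smooth $\OO[J]$-module, let $S(U^pJ,V)$ be the module of functions $\phi:G(F^+)\backslash G(\A_{F^+}^\infty)\to V$ with $\phi(gx)=x_p^{-1}\phi(g)$ for $x\in U^pJ$. It is exact in $V$.

Let $\rbar:G_F\to\GL_n(\F)$ be continuous, and write $\rhobar_v=\rbar|_{G_{K_v}}$. \emph{We assume the following throughout.}
\begin{itemize}
\item $\rbar|_{G_{F(\zeta_p)}}$ is irreducible, and $\rbar$ has split ramification; that is, it ramifies only at places which split over $F^+$.
\item $\rbar$ is the reduction of the representation $r_{\pi_0}$ attached to a regular algebraic, conjugate self-dual, cuspidal (RACSDC) representation $\pi_0$ of $\GL_n(\A_F)$, and $r_{\pi_0}$ is potentially diagonalizable at all places above $p$.
\item $[F(\zeta_p):F]$, and therefore also $p$, exceeds a sufficiently large constant depending only on $n$.
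\end{itemize}
Let $\m$ be the maximal ideal determined by $\rbar$ in the algebra of Hecke operators at the split places where $U^p$ is hyperspecial and $\rbar$ is unramified.

\begin{defn}
We say that $\rbar$ is \emph{modular of weight} $\sigma=\bigotimes_{v|p}\sigma_{\lambda_v}$ if $S(U^pU_p,\sigma)_\m\ne0$ for some $U^p$.
\end{defn}

We use without further comment the transfer between $G$ and $\GL_n$ \cite[Cor.~5.3, Thm.~5.4]{Lab}. We also use local-global compatibility at $p$ \cite{Car}: the Frobenius semisimplification of $\WD(r_\pi|_{G_{K_v}})$ is the Langlands parameter of $\pi_v\otimes|\det|^{(1-n)/2}$.

\section{Tame lifts}\label{sec:lifts}
Let $\chi=(\chi_1,\dots,\chi_n)$ be a tuple of characters $I_K\to\F^\times$ which extend to $G_K$. To a weight $\sigma_\lambda$ we attach the tuple $\chi(\lambda)$ given by $\chi_i=\omega((\lambda_{j,n+1-i})_j)$.

\begin{defn}
A representation $\rho:G_K\to\GL_n(\Qpbar)$ is \emph{of type $\chi$} if it is potentially semistable, its Hodge--Tate weights at every embedding are $0,\dots,n-1$, and $\WD(\rho)|_{I_K}\cong\bigoplus\tilde\chi_i$. For such a $\rho$, let $t_i(\rho)$ be $q^{-i(i-1)/2}$ times the trace of $\Art(\varpi_K)$ on the part of $\bigwedge^i\WD(\rho)$ where $I_K$ acts by $\tilde\chi_1\cdots\tilde\chi_i$. We say that $\rho$ is \emph{$\epsilon$-ordinary of type $\chi$} if moreover it is potentially crystalline and $v_p(t_i(\rho))<\epsilon$ for all $i$.
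\end{defn}

Write $\WD(\rho)^{\rm ss}=\bigoplus\xi_i$, in order of increasing valuation of $\xi_i(\Art\varpi_K)$, and put $\beta_i=q^{1-i}\xi_i(\Art\varpi_K)$. Weak admissibility gives $0\le v_p(\beta_1\cdots\beta_i)\le v_p(t_i(\rho))$.

Suppose that $\rho$ is $\epsilon$-ordinary with $\epsilon<1/3$. Then $|v_p(\beta_i)|<\epsilon$ for all $i$. After division by $q^{i(i-1)/2}$, every eigenvalue on $\bigwedge^i\WD(\rho)$ other than that on $\xi_1\cdots\xi_i$ has valuation greater than $f-2\epsilon>\epsilon$. So $\xi_1\cdots\xi_i$ must contribute to $t_i(\rho)$. We conclude that
\begin{equation}\label{eq:slopes}
\xi_i|_{I_K}=\tilde\chi_i\quad\text{and}\quad|v_p(\beta_i)|<\epsilon\qquad(1\le i\le n).
\end{equation}

\begin{lem}\label{lem:tamelift}
If $\rbar$ is modular of weight $\bigotimes\sigma_{\lambda_v}$, then each $\rhobar_v$ has a lift of type $\chi(\lambda_v)$.
\end{lem}
\begin{proof}
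Let $J\subset U_p$ be the upper triangular Iwahori subgroup, acting on the highest weight line by the character $\lambda$. The weight is a quotient of the reduction of $\operatorname{Ind}_J^{U_p}\tilde\lambda$, so $S(U^pJ,\tilde\lambda)_\m\neq0$ by exactness. An eigenform in this space gives a RACSDC representation $\pi$ of weight zero with $r_\pi$ lifting $\rbar$. Each $\pi_v$ is a subquotient of a principal series whose characters restrict to the $\tilde\lambda_{v,i}^{-1}$ on the units, so $r_\pi|_{G_{K_v}}$ is of type $\chi(\lambda_v)$.
\end{proof}

\begin{prop}\label{prop:smallslope}
Given $\sigma=\bigotimes\sigma_{\lambda_v}$, there is an $\epsilon>0$ with the following property. Suppose that $\pi$ is RACSDC with split ramification, that $r_\pi$ lifts $\rbar$, and that each $r_\pi|_{G_{K_v}}$ is $\epsilon$-ordinary of type $\chi(\lambda_v)$. Then $\rbar$ is modular of weight $\sigma$.
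\end{prop}
\begin{proof}
Fix $\OO$, independently of $\pi$, so that $\m$ and $\sigma$ are defined over $\OO/\varpi$. We write the proof for one place above $p$. In general one takes the product over $v|p$ of all of the groups and elements below.

Let $Q=\mathsf M\sN$ be the standard parabolic whose Levi has as simple roots those $i$ with $\lambda_{j,i}=\lambda_{j,i+1}$ for all $j$. Let $J\subset U_p$ be the corresponding parahoric subgroup. It acts on a highest weight vector $x_\lambda\in\sigma$ by a character $\lambda$. Let $\sN^-_0$ be the group of integral points of the opposite unipotent radical, and put $\sN_1^-=\sN_0^-\cap J$. Let $t=\diag(\varpi_K^{m_1},\dots,\varpi_K^{m_n})$, where $m_i$ is the number of the block of $\mathsf M$ containing $i$. The Hecke operator $[JtJ]$ on $S(U^pJ,\tilde\lambda)$ is
\[
(\mathsf T\phi)(g)=\sum_{x\in\sN_1^-/t\sN_1^-t^{-1}}\phi(gxt)=\sum_{y\in t^{-1}\sN_1^-t/\sN_1^-}\phi(gty).
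\]

Suppose that $\rbar$ is not modular of weight $\sigma$, and let $\phi\in S(U^pJ,\lambda)_\m$. The function $g\mapsto\sum_{y\in U_p/J}\phi(gy)\,yx_\lambda$ lies in $S(U^pU_p,\sigma)_\m$, so it is zero. The coefficient of $x_\lambda$ in $yx_\lambda$ is a product of powers of the leading principal minors of $y$. It vanishes unless $y\in\sN_0^-J$, and it is $1$ on $\sN^-_0$. Hence $\sum_{y\in\sN_0^-/\sN_1^-}\phi(gy)=0$ for all $g$. As $t^{-1}\sN_1^-t\supset\sN_0^-$, we get $\mathsf T\phi=0$. So, whatever $U^p$ is, the eigenvalues of $\mathsf T$ on $S(U^pJ,\tilde\lambda)_\m$ are divisible by $\varpi$.

On the other hand $\pi_v$ is generic and its parameter has no monodromy. It is therefore the irreducible normalised induction, from the lower triangular Borel $B^-$, of the character $\vartheta$ with $\vartheta_{n+1-i}=(\xi_i\circ\Art)|\cdot|^{(n-1)/2}$. By \eqref{eq:slopes}, $\vartheta$ agrees with $\tilde\lambda^{-1}$ on the units. So evaluation at $1$ is a nonzero functional on the $(J,\tilde\lambda^{-1})$-eigenspace of $\pi_v$. By the first formula for $\mathsf T$, this functional is an eigenvector for $\mathsf T$ with eigenvalue
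\[
\delta_{B^-}^{-1/2}(t)\vartheta(t)=\prod_i\beta_i^{m_{n+1-i}}.
\]
Its valuation is less than $n^2\epsilon$. This is a contradiction if $\epsilon$ is small.
\end{proof}

\section{Necessary conditions}\label{sec:necessary}
\subsection{Models from tame lifts}
\begin{prop}\label{prop:elim}
If $\rhobar$ has a lift of type $\chi(\lambda)$, then $\sigma_\lambda\in W_{e+4n}(\rhobar)$.
\end{prop}
\begin{proof}
The lift becomes semistable over $L=K(\varpi_K^{1/(q-1)})$. Let $\mathfrak M$ be its Breuil--Kisin module over $L$ \cite{Kis06}, with its descent data to $K$ (see \cite{CL}). Let $E$ be the Eisenstein polynomial of $\varpi_K^{1/(q-1)}$. As the Hodge--Tate weights are $0,\dots,n-1$, the map $\bigwedge^i\varphi$ is divisible by $E^{i(i-1)/2}$, and $\det\varphi$ is a unit times $E^N$. Modulo $p$ we have $E=u^e$.

So the reduction of $\mathfrak M$ is a $\Gal(L/K)$-stable lattice in $M(\rhobar)\otimes k((u^{1/(q-1)}))$ whose Frobenius matrices $C_j$ have exponents in $\Delta(e,e)$. We may compute them in bases $\be'_j$ whose $i$th vectors are eigenvectors with character $\omega((\lambda_{l,i})_l)$. Define $z_j$ by \eqref{eq:z} with $a=\lambda$. On the $j$th component, $\Gal(L/K)$ acts on $u^{z_{j,i}}$ by this same character. Hence $\be'_ju^{-z_j}$ is a basis of $M_j$. The Frobenius matrices in these bases are $(u^{z_j}C_ju^{-z_j})u^{\lambda_j}$.
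\end{proof}

\subsection{The tame case}\label{sec:tame}
We recall the standard description of tame $\varphi$-modules. If $\rhobar$ is tame, there are bases $\be_j$ and vectors $y_j\in\Z_{(p)}^n$ such that
\begin{equation}\label{eq:tame}
g_j=u^{-y_j}A_ju^{py_{j-1}}
\end{equation}
lies in $\GL_n(\F)$. The classes of the $y_{j,i}$ modulo $\Z$ are the exponents of the characters of $\rhobar|_{I_K}$ with respect to the fundamental characters. So these multisets determine, and are determined by, $\rhobar|_{I_K}$. By rescaling and permuting the bases we may replace $y_j$ by any vector with the same multiset of classes.

For $w\in S_n^f$ and $\mu\in(\Z^n)^f$, let $\tau(w,\mu)$ be the restriction to inertia of the tame representation with Frobenius matrices $w_ju^{\mu_j}$. For this representation we may take $g_j=w_j$, with the $y_j$ determined by
\begin{equation}\label{eq:mu}
\mu_j=w_j^{-1}y_j-py_{j-1}.
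\end{equation}
Conversely, suppose that we are given \eqref{eq:tame} with $g_j$ merely integrally invertible. Choose $w_j$ so that the entries of $g_j$ in the positions $(w_j(i),i)$ are units. Then \eqref{eq:mu} defines integral vectors $\mu_j$, and $\rhobar|_{I_K}\cong\tau(w,\mu)$.

\begin{defn}
A tame $\rhobar$ has a \emph{presentation of weight $a$ in $\Delta(e_0,h)$} if $\rhobar|_{I_K}\cong\tau(w,a+\nu)$ for some $w$ and some $\nu_j\in\Z^n\cap\Delta(e_0,h)$. We let $W_h^?(\rhobar)$ be the set of $\sigma_\lambda$ such that $\rhobar$ has a presentation of weight $\lambda$ in $\Delta(e,h)$.
\end{defn}

\begin{lem}\label{lem:tame}
Let $\rhobar$ be tame and let $a$ be bounded. Let $e_0\ge1$ be an integer, let $0\le h\le e_0+4n$, and put $s=\lceil e_0/p\rceil$. All models and presentations below have weight $a$.
\begin{enumerate}
\item If $\rhobar$ has a presentation in $\Delta(e_0,h)$, it has a model in $\Delta(e_0,h+O(s))$.
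\item If $\rhobar$ has a model in $\Delta(e_0,h)$, it has a presentation in $\Delta(e_0,h+O(s))$.
\item If $h\ge2(p+1)/n$ and $\det\rhobar|_{I_K}=\omega((e_0N+\sum_ia_{j,i})_j)$, then $\rhobar$ has a presentation in $\Delta(e_0,h)$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The solution of \eqref{eq:mu} with $\mu=a+\nu$ has $y_j=O(s)$. By the discussion above, $\rhobar$ has Frobenius matrices
\[
u^{y_j}g_ju^{-py_{j-1}}=(u^{y_j}g_jw_j^{-1}u^{-y_j})\,w_ju^{\nu_j}\,u^{a_j}
\]
with $g_j\in\GL_n(\F)$. The first factor has unit determinant and entries of valuation at least $-O(s)$.

(2) Let $\be_j$ be bases giving the model. There are two norms on $M_j$. For the first, $\be_ju^{z_j}$ is orthonormal. For the second, the rescaled bases with constant Frobenius matrices in \eqref{eq:tame} are orthonormal. Any two norms have a common orthogonal basis. So, without changing the first norm, we may assume that $\be_ju^{y_j}$ is orthonormal for the second, for some $y_j$. Then \eqref{eq:tame} holds with $g_j$ integrally invertible.

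Put $\zeta_j=y_j-z_j$. The matrix $u^{-z_j}A_ju^{pz_{j-1}}=u^{\zeta_j}g_ju^{-p\zeta_{j-1}}$ has exponents in $\Delta(e_0,h+4n)$. Suitably ordered, these exponents differ from $-p\zeta_{j-1}$ by at most $\max_i|\zeta_{j,i}|$ in each coordinate. Taking the maximum over $j$ gives $\zeta_j=O(s)$. Now choose $w$ and $\mu$ as after \eqref{eq:mu}. Then $\mu_j-a_j=-p\zeta_{j-1}+O(s)$, and its coordinates sum to $e_0N$. So it lies in $\Delta(e_0,h+O(s))$.

(3) Write $\rhobar|_{I_K}\cong\tau(w,\mu)$. For any $\zeta\in(\Z^n)^f$ we may replace $\mu_j$ by $\mu_j+p\zeta_{j-1}-w_j^{-1}\zeta_j$. By the hypothesis on the determinant we can arrange that the coordinates of each $\mu_j-a_j$ sum to $e_0N$. There are then real vectors $\zeta_j^*$ of sum zero which move every $\mu_j-a_j$ to the centre of $\Delta(e_0,h)$.

Let $\zeta_j$ be an integral vector of sum zero nearest to $\zeta^*_j$. Any two coordinates of $x=\zeta_j-\zeta_j^*$ differ by at most $1$. So $x_I=\frac1n\sum_{i\in I,\,l\notin I}(x_i-x_l)\ge-\langle I\rangle/n$, that is, $x\in\frac2n\Pi$. Thus $\zeta$ moves $\mu_j-a_j$ into $\Delta(e_0,2(p+1)/n)$.
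\end{proof}

\section{Limits of ordinary representations}\label{sec:limits}
Let $\cX_K$ be the stack of rank $n$ \'etale $(\varphi,\Gamma)$-modules of \cite{EG}. Its $\F$-points are the representations $G_K\to\GL_n(\F)$.

\begin{defn}
A \emph{$\chi$-flag} on $\rhobar$ is a $G_K$-stable increasing complete flag such that $\gr_i|_{I_K}=\chi_i\epsbar^{1-i}$, and $\gr_i/\gr_l\notin\{1,\epsbar\}$ for all $i\ne l$. We let $\cZ_\chi$ be the closure in $\cX_K$ of the set of $\F$-points which have a $\chi$-flag.
\end{defn}

The second condition can always be achieved by unramified twists of the $\gr_i$, so it places no restriction on $\chi$. The goal of this section is the following result.

\begin{thm}\label{thm:limit}
There is a constant $C$, depending only on $n$, with the following property. Let $a$ be bounded, let $1\le e_0\le e$ be an integer, and let $0\le h\le e_0-C\lceil e_0/p\rceil$. Suppose that $\rhobar$ has ramification at most $h$, and has a model of weight $a$ in $\Delta(e_0,h)$. Then $\rhobar\in\cZ_\chi$, where $\chi$ is defined by
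\[
\chi_i\epsbar^{1-i}|_{I_K}=\omega((a_{j,i}+e_0(i-1))_j).
\]
\end{thm}

\subsection{Families of $\varphi$-modules}
Let $R$ be an algebra of finite type over a finite subfield of $\F$. By \cite[Prop.~2.7.8]{EG}, the objects of $\cX_K(R)$ are the projective \'etale $\varphi$-modules of rank $n$ over $\mathbf C^\flat\widehat\otimes_{\F_p}R$ with a continuous semilinear action of $G_K$ commuting with $\varphi$. We extend $\val$ to this ring, and to matrices over it, by means of the filtration by the $u^r\OO_{\mathbf C^\flat}\widehat\otimes R$. For an invertible matrix $A$ put $H(A)=-\val A-\val A^{-1}$. A tuple $(A_j)$ is regarded as one matrix over $(k\otimes R)((u))$. Write $\theta=u\,d/du$.

\begin{lem}\label{lem:canonical}
Let $A\in\GL_n(\mathbf C^\flat\widehat\otimes R)$ and let $c>H(A)/(p-1)$.
\begin{enumerate}
\item For each $g\in G_K$ there is at most one $X_g$ with $\val(X_g-1)\ge c$ and $X_g\,g(A)=A\varphi(X_g)$.
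\item Suppose that $\val(g(A)A^{-1}-1)\ge c$ for all $g\in G_K$. Then the $X_g$ exist, and make the $\varphi$-module with matrix $A$ into an object of $\cX_K(R)$. If $A$ is upper triangular then so is $X_g$, and if $g(A)=A$ then $X_g=1$.
\item The hypothesis of (2) holds if $A\in\GL_n((k\otimes R)((u)))$ and $\val(\theta(A)A^{-1})\ge-d$, where $0\le d\le e-c$.
\end{enumerate}
\end{lem}
We call the action in (2) \emph{canonical}.
\begin{proof}
The map $X\mapsto A\varphi(X)g(A)^{-1}$ takes a difference of valuation $r\ge c$ to one of valuation at least $pr-H(A)$. So it is a contraction, which gives (1). Under the hypothesis of (2) it preserves the ball $\val(X-1)\ge c$, and $X_g$ is the limit of the iterates of $1$. The convergence is uniform in $g$, which gives continuity. The cocycle relation follows from (1).

For (3), write $g(u)=(1+x)u$, so that $\val x\ge ep/(p-1)\ge e$. Then
\[
g(A)A^{-1}=\sum_{l\ge0}x^l\,\binom\theta l(A)\,A^{-1},\qquad\text{where }\binom\theta l u^m=\binom ml u^m .
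\]
By induction $\val(\theta^l(A)A^{-1})\ge-ld$. For $1\le l<p$ the operator $\binom\theta l$ is a polynomial of degree $l$ in $\theta$, so the $l$th term has valuation at least $l(e-d)\ge c$. For $l\ge p$ it has valuation at least $pe-H(A)\ge c$.
\end{proof}

\begin{lem}\label{lem:ramification}
Suppose that $\rhobar$ has ramification at most $r$, where $0\le r<e-1$. Let $A$ be its Frobenius matrix in a basis $\be$ of $M(\rhobar)$. Define $X_g$ by $g(\be)=\be X_g$ in $\rhobar\otimes\mathbf C^\flat$, and put $r'=r+2+H(A)/(p-1)$. Then
\[
\val(\theta(A)A^{-1})\ge-r'\qquad\text{and}\qquad\val(X_g-1)\ge e-r'\quad(g\in G_K).
\]
\end{lem}
\begin{proof}
Let $L/K$ be cut out by $\rhobar$, with residue field $k'$ and maximal unramified subextension $L_0$. Let $y$ be a uniformiser of $L$, with minimal polynomial $E$ over $L_0$. With $\val\varpi_K=1$, put $\mathfrak d=\val E'(y)$. Let $\iota$ be the largest valuation of a difference of two distinct roots of $E$, or $0$ if $L=L_0$. Then $\mathfrak d+\iota\le r+1<e$ by \cite[Prop.~1.3]{Fon}.

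Since $\OO_{L_0}/p=k'[u]/u^e$, we can choose an Eisenstein polynomial $E^\flat$ over $k'[[u]]$ congruent to $E$. Compare the Newton polygons of $E$ and $E^\flat$ expanded about a root of $E$. This shows that each root of $E$ is congruent modulo $u^{e-\mathfrak d}$ to a root of $E^\flat$. As $e-\mathfrak d>\iota$, we get a bijection between the two sets of roots. It preserves valuations of differences and is equivariant for $G_\infty\cap G_{L_0}$.

Let $x$ correspond to $y$. Then the field cut out by $\rhobar|_{G_\infty}$ is $L^\flat=k'((x))$. Also $G_K=G_LG_\infty$, because $E^\flat$ is irreducible. Any $g\in G_L$ fixes $x$ modulo $u^{e-\mathfrak d}$, and differentiating $E^\flat(x)=0$ gives $\val\theta(x)\ge-\mathfrak d$. Write $z\in L^\flat$ as a power of $u$ times an element of valuation in $[0,1)$. We obtain
\[
\val(gz-z)\ge\val z+e-r-2\quad(g\in G_L),\qquad\val\theta(z)\ge\val z-r-2 .
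\]

Let $P\in\GL_n(L^\flat\otimes\F)$ express $\be$ in terms of a basis of $\rhobar$. Then $\varphi(P)=PA$, so $H(P)\le H(A)/(p-1)$. Since $\theta\varphi=0$ we have $\theta(A)A^{-1}=-P^{-1}\theta(P)$. Finally $X_g=P^{-1}g(P)$ for $g\in G_L$, and $X_g=1$ for $g\in G_\infty$. Both estimates follow.
\end{proof}

For the next lemma, let $\varphi_q$ act $R$-linearly on $R((T))$ by $T\mapsto T^q$. Let $L$ be a projective $R[[T]]$-module of rank $n$, with a semilinear map $\varphi_q$ on $L[1/T]$, and let $\gamma_1<\dots<\gamma_n$ be integers. We say that $L$ is \emph{ordinary with exponents $\gamma$} if for each $i$ the operator $\Phi_i=T^{-\gamma_{[i]}}\bigwedge^i\varphi_q$ preserves $\bigwedge^iL$, and has unit trace modulo $T$.

\begin{lem}\label{lem:flag}
If $L$ is ordinary with exponents $\gamma$, then it has a unique $\varphi_q$-stable complete flag of direct summands such that $\varphi_q$ acts on $\gr_i$ by a unit times $T^{\gamma_i}$.
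\end{lem}
\begin{proof}
Modulo $T$ we have $\bigwedge^2\Phi_1=0$, so $\Phi_1$ is a unit times a projector of rank one. On the lines of $L$ lifting the image of this projector, $\Phi_1$ induces a contraction. Let $L_1$ be its unique fixed point, and put $L'=L/L_1$. Consider the exact sequences
\[
0\to L_1\otimes\textstyle\bigwedge^{i-1}L'\to\bigwedge^iL\to\bigwedge^iL'\to0 .
\]
The submodules show that the operators for $L'$ and $(\gamma_2,\dots,\gamma_n)$ are integral. Then $\Phi_i$ vanishes modulo $T$ on $\bigwedge^iL'$, so these operators have unit trace. We conclude by induction.
\end{proof}

\subsection{Lattices with a connection}
Let $\Bbbk\supset\F$ be an algebraically closed field. We consider $\Bbbk[[u]]$-lattices $L$ in the space $\Bbbk((u))^n$ of row vectors, as points of the affine Grassmannian. If $L$ is spanned by the rows of $B$, let $m_I(L)$ be the least valuation of a minor of $B$ with set of columns $I$. For an irreducible variety $Z$ of lattices, $m_I(Z)$ denotes the generic value of $m_I$, which is also its minimum. We use the same convention for the other invariants below.

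We say that $L$ is \emph{within $r$ of} $x\in\Z^n$ if $m_{[n]}(L)=x_{[n]}$ and $m_I(L)\ge x_I-r\langle I\rangle/2$ for all $I$. This says that the exponents of $Bu^{-x}$ lie in $r\Pi$. So it depends only on the relative position of $L$ and the row span of $u^x$.

For $w\in S_n$ define $\nu_w(L)\in\Z^n$ by $\nu_w(L)_{w([i])}=m_{w([i])}(L)$ for all $i$. If the coordinates are ordered by $w$, then $L$ has an upper triangular basis matrix with diagonal $u^{\nu_w(L)}$. This matrix is unique if we require the entries above the diagonal in column $l$ to be Laurent polynomials of degree less than $\nu_w(L)_l$.

If $w'$ is obtained from $w$ by exchanging $w(i)$ and $w(i+1)$, then $\nu_{w'}$ is obtained from $\nu_w$ by adding some $\ell\ge0$ in position $w(i)$ and subtracting it in position $w(i+1)$. We call these integers $\ell$ the \emph{edge lengths} of $L$. For $w=1$ and $\nu=\nu_1(L)$, the integer $\ell$ is the least one such that the entry in position $(i,i+1)$ is divisible by $u^{\nu_{i+1}-\ell}$.

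Let $d\ge2$ be an even integer and let $a\in\Bbbk[[u]]^n$. Put $\nabla=\theta+\diag(a)$, and let $Y(a,d)$ be the closed set of lattices with $u^d\nabla L\subset L$. We say that $a$ is \emph{nonresonant} if $a_i(0)-a_l(0)\notin\F_p$ for $i\ne l$.

\begin{lem}\label{lem:cells}
\begin{enumerate}
\item If $a$ is nonresonant, then each set $\{L\in Y(a,d):\nu_w(L)=\nu\}$ is irreducible of dimension $dN$, and all edge lengths on $Y(a,d)$ are at most $d$.
\item Let $Z\subset Y(a,d)$ be irreducible of dimension at least $dN-c$, with all of its points within $r$ of $x$. Put $b=c$ if $a$ is nonresonant, and $b=c+N\lceil r(n-1)/p\rceil$ otherwise. Then the edge lengths of $Z$ are at least $d-b$, and
\begin{equation}\label{eq:upper}
m_I(Z)\le x_I+(r/2-d+b)\langle I\rangle\quad\text{for all }I.
\end{equation}
\end{enumerate}
\end{lem}
\begin{proof}
By symmetry take $w=1$. A lattice with $\nu_1(L)=\nu$ is given by its intersection $L'$ with $0\times\Bbbk((u))^{n-1}$, together with its first row $(u^{\nu_1},\zeta)$, where $\zeta\in\Bbbk((u))^{n-1}/L'$. It lies in $Y(a,d)$ if and only if
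\[
u^d\nabla L'\subset L'\quad\text{and}\quad D\zeta\in u^{-d}L',\qquad\text{where }D=\nabla-a_1-\nu_1 .
\]
If $a$ is nonresonant, $D$ is bijective and preserves the valuation of each coordinate. So the possible $\zeta$ form the space $D^{-1}(u^{-d}L')/L'$, of dimension $d(n-1)$. Moreover $\val\zeta_2\ge\nu_2-d$. By induction the set in (1) is an iterated vector bundle of dimension $dN$, and (1) follows.

For (2), put $\zeta$ in normal form, and filter the space of possible $\zeta$ by the position $l$ of the first nonzero coordinate. That coordinate satisfies
\[
(\theta+a_l-a_1-\nu_1)\zeta_l\in u^{\nu_l-d}\Bbbk[[u]] .
\]
So either $\val\zeta_l\ge\nu_l-d$, or $\val\zeta_l+a_l(0)-a_1(0)-\nu_1=0$ in $\Bbbk$. The second case does not occur if $a$ is nonresonant. In general we have $\val\zeta_l\ge x_l-r(n-1)/2$ and $\nu_l\le x_l+r(n-1)/2$, so it allows at most $\lceil r(n-1)/p\rceil$ values of $\val\zeta_l$.

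Repeating this for each row, we see that each of the $N$ positions above the diagonal contributes at most $d+(b-c)/N$ to $\dim Z$. The position $(i,i+1)$ contributes at most the corresponding edge length $\ell$. Hence $\ell\ge d-b$.

Now choose an ordering which begins with $I$, and reverse it by exchanging each pair of indices once. Exactly $\langle I\rangle$ of the exchanges involve an element of $I$ and an element of its complement $I^c$. Therefore
\[
m_{[n]}(Z)-m_{I^c}(Z)-m_I(Z)\ge(d-b)\langle I\rangle .
\]
Together with $m_{I^c}(Z)\ge x_{I^c}-r\langle I\rangle/2$, this gives \eqref{eq:upper}.
\end{proof}

\begin{lem}\label{lem:walk}
Suppose that $a$ is nonresonant and that $L_0\in Y(a,d)$ is within $d$ of $x$. Then $L_0$ lies on an irreducible subvariety of $Y(a,d)$ of dimension $dN$, all of whose points are within $d+C_1$ of $x$. Here $C_1$ depends only on $n$.
\end{lem}
\begin{proof}
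Let $Z$ be the closure of one of the sets in Lemma \ref{lem:cells}(1). By the two parts of that lemma, all edge lengths of $Z$ are equal to $d$. So there is a $y\in\Z^n$ with $m_I(Z)=y_I-d\langle I\rangle/2$ for all $I$. Comparing dimensions, we see that for every $w$ the variety $Z$ is the closure of the set $\nu_w=y+dw\eta_0$. We denote it by $Z_y$. Its points are within $d$ of $y$, and the $Z_y$ cover $Y(a,d)$.

Choose $y$ with $L_0\in Z_y$ so that the Euclidean norm of $\xi=y-x$ is minimal. We have $\xi_{[n]}=0$, and it suffices to show that $\xi=O(1)$. Assume that $\xi\ne0$. Permute the coordinates so that $\xi$ is nondecreasing, and let $\xi_{i+1}-\xi_i$ be its largest gap. Then $\xi_{[i]}<0$, so $m_{[i]}(L_0)>m_{[i]}(Z_y)$.

The locus in $Z_y$ where $m_{[i]}$ exceeds its generic value $m$ is the zero locus of the map
\[
\textstyle\bigwedge^iL/u\bigwedge^iL\to u^m\Bbbk[[u]]/u^{m+1}\Bbbk[[u]]
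\]
given by the first Pl\"ucker coordinate. So it has a component $Z'$ through $L_0$ of dimension at least $dN-2^n$. Put $\beta=\nu_1(Z')-\nu_1(Z_y)$. By \eqref{eq:upper} we have $0\le\beta_{[l]}\le2^nn^2$ for all $l$, while $\beta_{[i]}\ge1$ and $\beta_{[n]}=0$.

Now $L_0\in Z'\subset Z_{y+\beta}$. By the minimality of $\xi$,
\[
0\le|\xi+\beta|^2-|\xi|^2=|\beta|^2-2\sum_l\beta_{[l]}(\xi_{l+1}-\xi_l)\le|\beta|^2-2(\xi_{i+1}-\xi_i).
\]
So all gaps of $\xi$ are $O(1)$.
\end{proof}

The connections which come from Galois representations have $a\in\Z^n$, and so are resonant. We reach them by specialisation.

\begin{prop}\label{prop:family}
Let $\Bbbk=\F$ and $a\in\Z^n$, and let $L_0\in Y(a,d)$ be within $d$ of $x$. Then $L_0$ lies on an irreducible subvariety $Z\subset Y(a,d)$ whose points are within $d+C_1$ of $x$, and which satisfies
\[
m_I(Z)=x_I-d\langle I\rangle/2+O(\lceil d/p\rceil)\quad\text{for all }I.
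\]
\end{prop}
\begin{proof}
The row span $\Lambda$ of $u^x$ is stable under $\nabla$. Choose a basis of $\Lambda$ adapted to $L_0$. Let $\Xi$ be an endomorphism which is diagonal in this basis, with distinct eigenvalues in $\F$. It preserves both $\Lambda$ and $L_0$. Put $\nabla_t=\nabla+t\Xi$. Let $\cY\to\A^1$ be the variety of pairs $(t,L)$ such that $u^d\nabla_tL\subset L$ and $L$ is within $d+C_1$ of $x$. It contains $\A^1\times\{L_0\}$.

Over an algebraic closure of $\F(t)$, the differences of the eigenvalues of $\nabla_t$ on $\Lambda/u\Lambda$ have poles at $t=\infty$. So they do not lie in $\F_p$. By successive approximation modulo powers of $u$, the lattice $\Lambda$ then has a basis in which $\nabla_t=\theta+\diag(a')$ for a nonresonant tuple $a'$ of power series.

By Lemma \ref{lem:walk}, the generic fibre of $\cY$ has dimension at least $dN$ at $L_0$. By the semicontinuity of fibre dimension, the same is true of the fibre at $t=0$. Let $Z$ be a component of that fibre through $L_0$ of dimension at least $dN$, and apply \eqref{eq:upper}.
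\end{proof}

\subsection{Conclusion of the proof}
\begin{proof}[Proof of Theorem \ref{thm:limit}]
Put $s=\lceil e_0/p\rceil$. We choose a large even integer $D_1$, and then an integer $D_2$ which is large compared with $D_1$. Both depend only on $n$, and the implied constants below do not depend on them. We take $C=2D_2$, so that $e_0\ge2D_2s$. Let $d$ be whichever of $e_0-D_2s$ and $e_0-D_2s-1$ is even, and put
\[
x=e_0\eta-(d+D_1s)\eta_0=\tfrac{e_0(n-1)}2\mathbf 1+(e_0-d-D_1s)\eta_0\in\Z^n.
\]

Let $A^0_j=B^0_ju^{a_j}$ be the given model, and let $L_j$ be the row span of $B_j^0$. It is within $h+e_0-d-D_1s\le d$ of $x$. For any matrix $A=Bu^{a_j}$ we have $\theta(A)A^{-1}=\nabla(B)B^{-1}$, where $\nabla=\theta+\diag(a_j)$ acts on the rows. So the row span of $B$ lies in $Y(a_j,d)$ if and only if $\val(\theta(A)A^{-1})\ge-d$.

As $H(A^0)=O(ps)$, Lemma \ref{lem:ramification} shows that $L_j\in Y(a_j,d)$. With Lemma \ref{lem:canonical}, it also shows that $\rhobar$ is given by the canonical action for $A^0$. Let $Z_j\ni L_j$ be given by Proposition \ref{prop:family}. Then
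\[
\nu^{(j)}:=\nu_1(Z_j)=e_0\eta-D_1s\eta_0+O(s).
\]

Call $L\in Z_j$ \emph{general} if $\nu_1(L)=\nu^{(j)}$. A basis matrix of a general $L$ has the form $B=Q\,u^{\nu^{(j)}}V$, with $Q\in\GL_n(\F[[u]])$ and $V$ upper unipotent. The entry $V_{il}$ is a ratio of two minors of $u^{\nu^{(j)}}V$, with columns $[i-1]\cup\{l\}$ and $[i]$. Hence
\[
\val V_{il}\ge x_l-x_i-O(s)\ge(D_2-D_1)s-O(s)\ge4n .
\]

We correct the difference between $\nu^{(j)}$ and $e_0\eta$ by multiplying on the left. Put $b=4n\eta_0$ and
\[
\gamma^{(j)}=e_0\eta-\nu^{(j)}-b=D_1s\eta_0+O(s).
\]
Its coordinates sum to zero and increase with gaps at least $4n$. Consider the matrices $g$ of Laurent polynomials of degree less than a large fixed bound, whose exponents lie in the convex hull of the permutations of $\gamma^{(j)}$. They form an open subset of a vector bundle over a Schubert variety, and so an irreducible variety. Let $\Omega_j$ be the variety of the matrices $u^bg$. It contains $1$, because $-b$ lies in the convex hull. It is stable under left multiplication by constant diagonal matrices.

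Consider all tuples $A=(P_jB_ju^{a_j})_j$, where $P_j\in\Omega_j$ and the row span of $B_j$ lies in $Z_j$. They satisfy
\[
H(A)=O(ps),\qquad\val(\theta(A)A^{-1})\ge-d-nD_1s-O(s).
\]
Since $e-d\ge D_2s$, Lemma \ref{lem:canonical} applies. Every algebraic family of such tuples therefore defines a morphism to $\cX_K$. Write $\rhobar(A)$ for the resulting representations.

Fix $B_j=Q_ju^{\nu^{(j)}}V_j$ with general row spans. For $P_j=u^bg$ in a dense open subset of $\Omega_j$, the $i$th leading principal minor of $gQ_j$ has valuation $\gamma^{(j)}_{[i]}$ for each $i$. Then $gQ_j=V^-t_ju^{\gamma^{(j)}}V^+$, where $V^-$ and $V^+$ are integral and lower and upper unipotent respectively, and $t_j$ is a diagonal matrix of units. Thus
\[
P_jB_j=(u^bV^-u^{-b})\cdot t_ju^{e_0\eta}\cdot(u^{-\nu^{(j)}}V^+u^{\nu^{(j)}})V_j .
\]
Both outer factors are congruent to $1$ modulo $u^{4n}$. They remain congruent to $1$ modulo $u$ after conjugation by the matrix $u^{z_j}$ of \eqref{eq:z}.

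Put $T=u^{1/(q-1)}$. It follows that the $\F[[T]]$-lattice spanned by $\be_0u^{z_0}$ is ordinary for $\varphi^f$. Indeed each $\Phi_i$ is, modulo $T$, a nonzero multiple of the projector onto the first Pl\"ucker coordinate. The flag of Lemma \ref{lem:flag} descends to $M_0$ by uniqueness, and gives a $G_\infty$-stable flag on $\rhobar(A)$. Normalise a generator of the top exterior power of its $i$th step to have first Pl\"ucker coordinate $1$ in the basis $\be_0$. Then $\varphi^f$ multiplies it by a series with leading term
\[
\prod_j\prod_{m\le i}t_{j,m}(0)\cdot u^{\sum_{l=0}^{f-1}p^l(a_{-l}+e_0\eta)_{[i]}} .
\]

Irreducible representations of $G_K$ are tame, and $G_\infty$ surjects onto the tame quotient. So the constituents of $\rhobar(A)$ are characters $\psi_i$ extending the graded pieces, and $\psi_i|_{I_K}=\chi_i\epsbar^{1-i}$. Multiplying $P_0$ by constant diagonal matrices twists the $\psi_i$ by arbitrary unramified characters. So on a dense subset of $\prod\Omega_j$ we have $\psi_i/\psi_l\notin\{1,\epsbar\}$ for $i\neq l$.

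For a character $\psi\ne\epsbar$, the map $H^1(G_K,\psi)\to H^1(G_\infty,\psi)$ is injective \cite[Lem.~5.4.2]{GLS}. By d\'evissage the same holds for any representation whose constituents are characters other than $1$ and $\epsbar$. So on this dense subset the first step of the flag is $G_K$-stable, and inductively the whole flag is a $\chi$-flag.

Since $\prod\Omega_j$ is irreducible and contains $1$, we deduce that $\rhobar((B_ju^{a_j})_j)\in\cZ_\chi$ whenever the row spans are general. Finally, on a neighbourhood of $L_j$ in $Z_j$ the tautological lattice has a basis which specialises to $B_j^0$. The general lattices are dense there, so $\rhobar=\rhobar(A^0)\in\cZ_\chi$.
\end{proof}

\section{Local lifts}\label{sec:local}
In this section there is no hypothesis on $e$ or on the ramification of $\rhobar$. We prove the following.

\begin{thm}\label{thm:lift}
If $\rhobar\in\cZ_\chi$ and $\epsilon>0$, then $\rhobar$ has a potentially diagonalizable lift which is $\epsilon$-ordinary of type $\chi$.
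\end{thm}

\subsection{Components of deformation rings in families}
Let $\cX\subset\cX_K$ be the closed substack of potentially crystalline representations of type $\chi$. It is a $p$-adic formal algebraic stack, flat and of finite type over $\OO$, and the potentially crystalline lifting rings are versal rings for it \cite[Prop.~4.8.10, Thm.~4.8.12]{EG}. These rings have regular generic fibre \cite[Thm.~3.3.8]{Kis08}.

If $\Spf B\to\cX$ is smooth, then $B$ is excellent. Its normalisation $B^\circ$ is finite over $B$, and is the ring of power-bounded elements of $B[1/p]$. Its formation commutes with smooth base change, so we obtain a finite morphism $\cX^\circ\to\cX$. The same construction applies to products of such stacks. It is functorial, because homomorphisms preserve power-bounded elements.

Normalisation also commutes with completion. So an $\F$-point of $\cX^\circ$ is a representation together with an irreducible component of its lifting ring. We call the point \emph{good} if the lifts on this component are potentially diagonalizable. This holds for all of them if it holds for one (see \cite[\S1.4]{BLGGT}).

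The Weil--Deligne representations form a family over each $B[1/p]$; see \cite[\S\S4.6--4.8]{EG} and \cite[\S6.1.9]{EGH}. So the $t_i$ of section \ref{sec:lifts} are elements of $B[1/p]$. They are bounded by $1$, and so they are functions on $\cX^\circ$.

Given a representation with a $\chi$-flag, an \emph{ordinary lift} is a lift of the representation and the flag with $\gr_i|_{I_K}=\tilde\chi_i\varepsilon^{1-i}$. Such a lift is of type $\chi$. It is potentially crystalline because $\gr_i/\gr_{i+1}\ne\varepsilon$ (see \cite[Lem.~3.1.4]{GG}), and its $t_i$ are units.

We parametrise ordinary lifts as follows. Start with the open formal subscheme of $\widehat{\mathbb G}_m^n$ which parametrises the unramified twists $\alpha_i$ of the $\gr_i$ allowed in a $\chi$-flag. Then adjoin the extension classes one step at a time. The Herr complex is perfect and compatible with base change \cite[Thm.~5.1.22]{EG}. At each step its $H^0$ and $H^2$ vanish on all fibres, so the extension classes form a vector bundle. We obtain a smooth affine formal scheme $\cV$ over $\OO$, with irreducible special fibre, and a morphism $\cV\to\cX$. As $\cV$ is normal, this lifts to $\cX^\circ$.

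The closure of the image of $\cV_\F$ in $\cX$ is $\cZ_\chi$. The points of $\cV$ which specialise to a given $\F$-point give all of its ordinary lifts. So these lifts lie on a single component of the lifting ring, which we call the \emph{ordinary component} of the flag.

\begin{defn}
A \emph{flagged family} is a normal irreducible algebraic stack $S$ of finite type over $\F$, with a family $D:S\to\cX_K$, and a complete flag on $D$ over a dense open substack $S^{\rm o}$ which is a $\chi$-flag at every $\F$-point.
\end{defn}

\begin{lem}\label{lem:label}
A flagged family has a unique lift $S\to\cX^\circ$ which sends each $\F$-point of $S^{\rm o}$ to the ordinary component of its flag.
\end{lem}
\begin{proof}
By the description of rank one families in \cite[\S7.2]{EG} and the construction of $\cV$, the family and its flag are locally on $S^{\rm o}$ pulled back from $\cV_\F$. As $S$ is reduced, $D$ factors through $\cX$. We also get local sections over $S^{\rm o}$ of the finite morphism $S\times_\cX\cX^\circ\to S$. They agree on $\F$-points, so they glue. Since $S$ is normal, the resulting section extends uniquely to $S$.
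\end{proof}

We say that an $\F$-point of $S$ is \emph{good} if its image in $\cX^\circ$ is good.

\begin{lem}\label{lem:good}
Let $(S,D)$ be a flagged family.
\begin{enumerate}
\item Let $S'\to S$ be a morphism whose image meets $S^{\rm o}$, with $S'$ normal and irreducible. Then a point of $S'$ is good for the pulled back family if and only if its image is good.
\item Let $K'/K$ be finite. If $D|_{G_{K'}}$ is a flagged family after shrinking $S^{\rm o}$, then it has the same good points as $D$.
\item Suppose that $\chi$ is trivial, and that
\[
D=\bigoplus_l\Sym^{n_l-1}(D_l)\otimes\epsbar^{-(n_1+\dots+n_{l-1})}\otimes\ur(\alpha_l).
\]
Here the $D_l$ are flagged families of rank two over $S$ with trivial $\chi$, the $\ur(\alpha_l)$ are families of unramified characters, and the flag on $D$ is the induced one. Then every point of $S$ is good.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) follows from the uniqueness in Lemma \ref{lem:label}. For (2), restriction to $G_{K'}$ induces a morphism between the normalisations. It takes ordinary lifts to ordinary lifts, so by uniqueness it is compatible with the two lifts of $S$. A representation is potentially diagonalizable if and only if its restriction to $G_{K'}$ is.

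For (3), let $\cY$ be the product over $l$ of a copy of the rank two Barsotti--Tate stack and a copy of $\widehat{\mathbb G}_m$. The displayed formula, with $\varepsilon$ in place of $\epsbar$, defines a morphism $\cY^\circ\to\cX^\circ$ which takes ordinary lifts to ordinary lifts. The proof of Lemma \ref{lem:label} lifts $S$ to $\cY^\circ$, and by uniqueness the composite is the given morphism $S\to\cX^\circ$.

Every $\F$-point of $\cY^\circ$ lifts to characteristic zero, by flatness. Two-dimensional Barsotti--Tate representations are potentially diagonalizable \cite[Lem.~4.4.1]{GK}. This property is preserved by symmetric powers, crystalline twists and direct sums.
\end{proof}

\subsection{Comparison with symmetric powers}
\begin{prop}\label{prop:good}
Let $(S,D)$ be a flagged family over a smooth curve. Suppose that the ratios $\alpha_i/\alpha_l$ for $i\neq l$ are nonconstant on $S^{\rm o}$. Then every point $s_0$ of $S$ is good.
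\end{prop}
\begin{proof}
By the hypothesis on the $\alpha_i$ and Lemma \ref{lem:good}(2), we may replace $K$ by any finite extension. So we may assume that $D_{s_0}$, $\chi$ and $\epsbar$ are trivial, and that the cyclotomic $\Z_p$-extension of $K$ is totally ramified. Write its field of norms as $k((T))\subset\mathbf C^\flat$. Taking the $\kappa_0$-component and $\varphi_q=\varphi^f$ identifies \'etale $\varphi$-modules over $(k\otimes R)((T))$ with \'etale $\varphi_q$-modules over $R((T))$.

\emph{Step 1: a larger flagged family.} Over a dense open subset of $S$, the $\varphi_q$-module of $D$ has a basis adapted to the flag in which its matrix $A$ is upper triangular, with diagonal entries independent of $T$. Let $m$ be a large integer, and put $b=2m\eta_0$ and $\mu=(q-1)b$. Rescaling the basis by $T^b$ replaces $A$ by $(T^{-b}AT^b)T^\mu$, and the first factor is integrally invertible. So we obtain a lattice which is ordinary with exponents $\mu$, and whose flag is the given one.

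Let $\cB$ be the stack of rank $n$ projective $R[[T]]$-modules with a $\varphi_q$ whose matrix lies in the reduced Schubert variety of $\mu$. Thus the exponents of $\varphi_q$ lie in the convex hull of the permutations of $\mu$. This is an algebraic stack of finite type, and the lattices of this kind in a given family of \'etale $\varphi_q$-modules form a projective scheme over the base \cite[\S2]{PR}. It is the quotient, by a smooth group, of an open subset of a vector bundle over the Schubert variety. So it is irreducible, and it is normal by \cite{Fal}. By properness our lattice extends to a morphism $S\to\cB$.

Let $\cK$ be the reduced projective scheme of such lattices in the trivial module $\F((T))^n$. The image of $s_0$ in $\cB$ comes from a point of $\cK$.

Now replace $K$ by a high layer of its cyclotomic $\Z_p$-extension. This does not change the field of norms, and makes $\val(g(T)/T-1)$ as large as we please for all $g\in G_K$. Lemma \ref{lem:canonical} then applies uniformly on $\cB$. The canonical action does not depend on the basis of the lattice, so we obtain a morphism $\cB\to\cX_K$. We arrange the same for the analogous stack in rank two, with the same $m$.

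In local bases of the lattices, the cocycles of $D$ on $S$ and of the constant trivial family on $\cK$ are continuous, and are trivial on the Galois group of the whole cyclotomic extension. So if the layer is high enough, Lemma \ref{lem:canonical}(1) shows that both families are pulled back from $\cB$.

On the nonempty open substack of $\cB$ which is ordinary with exponents $\mu$, Lemma \ref{lem:flag} gives a flag. It is $G_K$-stable by Lemma \ref{lem:canonical}(2). Its graded pieces are unramified, since $q-1$ divides $\mu$, and they are pairwise distinct on a dense open substack. So $\cB$ is a flagged family. By Lemma \ref{lem:good}(1) it suffices to show that every point of $\cK$ has good image in $\cB$.

The composite $\cK\to\cX$ is constant and $\cX^\circ\to\cX$ is finite. So the component attached to a point of $\cK$ is locally constant, and we need only find one good point on each connected component of $\cK$.

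\emph{Step 2: moving in $\cK$.} The connected group $\GL_n$ acts on $\cK$. By Borel's fixed point theorem, each connected component contains a lattice spanned by vectors $T^{\nu_i}e_i$, where $(e_i)$ is the standard basis. Choose such a $\nu$ with minimal norm; we may assume that it is nondecreasing. The exponents of $\varphi_q$ on this lattice are $(q-1)\nu$, so $\nu_{[i]}\ge b_{[i]}$ for all $i$. The indices $i$ at which equality holds cut $[n]$ into consecutive blocks, of sizes $n_1,n_2,\dots$.

We claim that $\nu$ is constant on each block. Its average over a block is that of $b$, which is an integer. So if the claim fails, some block contains indices $i<l$ with $\nu_l-\nu_i\ge2$. Let $\alpha\in\Z^n$ have entry $1$ in position $i$, entry $-1$ in position $l$, and zeros elsewhere. For $c\in\F$, replace the generator $T^{\nu_i}e_i$ by $T^{\nu_i}e_i+cT^{\nu_l-1}e_l$. The matrix of $\varphi_q$ acquires the single off-diagonal entry
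\[
c\,\bigl(T^{(q-1)(\nu_l-1)-1}-T^{(q-1)\nu_i-1}\bigr),
\]
so for $c\ne0$ its exponents are $(q-1)\nu-\alpha$.

These lattices lie in $\cK$. To see this, let $I\subset[n]$ have $r$ elements. If $\nu_I>b_{[r]}$, then $((q-1)\nu-\alpha)_I\ge\mu_{[r]}$. If $\nu_I=b_{[r]}$ and $0<r<n$, then $r$ is the end of a block and $\nu_r\le b_r<b_{r+1}\le\nu_{r+1}$. In that case $I=[r]$ and $\alpha_I=0$. As $c\to\infty$ the lattices tend to the one given by $\nu+\alpha$, which has smaller norm. This contradiction proves the claim.

\emph{Step 3: a good point.} Let $\nu^{(l)}$ be the value of $\nu$ on the $l$th block, and put $m'=(q-1)m$. For $t\in\A^1\setminus\{-1\}$ consider
\[
A_2(t)=\begin{pmatrix}1+t^2T^{-m'}&tT^{-m'}\\t&1\end{pmatrix},\qquad
A(t)=\bigoplus_l(1+t)^l\,T^{(q-1)\nu^{(l)}}\Sym^{n_l-1}A_2(t).
\]
For $t\ne0$, the matrix $A_2(t)$ is ordinary with exponents $(-m',m')$. The leading coefficients of $\varphi_q$ on its graded pieces are $t^2$ and $t^{-2}$. It follows that $A(t)$ is ordinary with exponents $\mu$, that its flag is the one induced from $A_2(t)$, and that its graded pieces are distinct for general $t$. So $A(t)$ defines a morphism to $\cB$ to which Lemma \ref{lem:good}(1) applies.

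By uniqueness, the canonical action for $A(t)$ is built from those for $A_2(t)$ and for the scalar factors. The scalar factors give unramified characters. So all points of this family are good, by Lemma \ref{lem:good}(3). Finally $A(0)=T^{(q-1)\nu}$ is the image of the point of $\cK$ found in Step 2.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lift}]
Choose a smooth chart $U\to\cZ_\chi$ with a point $u_0$ over $\rhobar$. Some irreducible component $V$ of $\cV_\F\times_{\cZ_\chi}U$ has $u_0$ in the closure of its image, and $V$ is dominant over $\cV_\F$. Compactify $V$ over $U$. Choose an irreducible curve through a point above $u_0$, and through two points of $V$ at which each ratio $\alpha_i/\alpha_l$ takes different values. Its normalisation is a flagged family $S$ as in Proposition \ref{prop:good}, with a point $s_0$ such that $D_{s_0}\cong\rhobar$. So $s_0$ is good.

Let $\widehat B$ be the completed local ring of a chart $\Spf B^\circ$ of $\cX^\circ$ at a point over the image of $s_0$. It is normal and flat over $\OO$, and its $\Qpbar$-points give potentially diagonalizable lifts of $\rhobar$ of type $\chi$. The function $t=t_1\cdots t_n$ does not vanish on $S^{\rm o}$, so it is not nilpotent in $\widehat B/\varpi$.

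Suppose that $v_p(t)\ge\epsilon$ at every $\Qpbar$-point of $\widehat B$. Then $t^r/\varpi$ is bounded by $1$ for large $r$. By normality it lies in $\widehat B$ \cite[Thm.~7.4.1]{dJ}, which is a contradiction. So there is a point with $v_p(t)<\epsilon$, and this is the required lift.
\end{proof}

\section{The main theorems}\label{sec:main}
We return to the global setting and the assumptions of section \ref{sec:notation}. Write $e_v$ for the ramification index of $K_v$. We globalise our local lifts by means of the following consequence of known lifting theorems.

\begin{thm}\label{thm:global}
Let $\epsilon>0$. Suppose that each $\rhobar_v$ has a potentially diagonalizable lift $\rho_v$ which is $\epsilon$-ordinary of type $\chi_v$. Then there is a RACSDC representation $\pi$ with split ramification such that $r_\pi$ lifts $\rbar$ and each $r_\pi|_{G_{K_v}}$ is $\epsilon$-ordinary of type $\chi_v$.
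\end{thm}
\begin{proof}
Since $\rbar$ comes from $\pi_0$, it extends to an odd homomorphism from $G_{F^+}$ to the group $\mathcal G_n=(\GL_n\times\GL_1)\rtimes\Z/2\Z$. We consider lifts which have the same multiplier as $r_{\pi_0}$, and whose determinant on $G_F$ is $\varepsilon^{-N}$ times a finite order character of order prime to $p$.

As $p\nmid n$, we can twist each $\rho_v$ by an unramified character with trivial reduction so that it has this determinant. This does not affect the hypotheses. At the other places where $\rbar$ ramifies, we take suitable twists of the restrictions of $r_{\pi_0}$.

Now we apply \cite[Thm.~A]{FKP}. It concerns an odd representation which is absolutely irreducible over $F(\zeta_p)$, with $p$ and $[F(\zeta_p):F]$ large in terms of the group, together with local lifts which are de Rham and regular above $p$. It produces a geometric lift which lies on chosen components through the local lifts, and which is congruent to them modulo any prescribed power of $p$. The residual representation is trivial at the auxiliary primes used in its construction, so these split in $F$.

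We choose the potentially crystalline components through the $\rho_v$. The resulting lift $r$ is potentially diagonalizable above $p$. It is $\epsilon$-ordinary if the congruence is deep enough, because the $t_i$ are continuous. Finally $r$ is polarized, $\rbar$ is potentially diagonalizably automorphic and irreducible over $F(\zeta_p)$, $\zeta_p\notin F$, and $p\ge2(n+1)$. So $r$ is automorphic by \cite[Thm.~4.2.1]{BLGGT}.
\end{proof}

\begin{thm}\label{thm:geometric}
If $\rhobar_v\in\cZ_{\chi(\lambda_v)}$ for all $v|p$, then $\rbar$ is modular of weight $\bigotimes\sigma_{\lambda_v}$.
\end{thm}
\begin{proof}
Take $\epsilon$ as in Proposition \ref{prop:smallslope}, and apply Theorems \ref{thm:lift} and \ref{thm:global}.
\end{proof}

\begin{thm}\label{thm:main}
There is a constant $C$, depending only on $n$, such that the following hold for every Serre weight $\sigma=\bigotimes_{v|p}\sigma_v$.
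\begin{enumerate}
\item If $\rbar$ is modular of weight $\sigma$, then $\sigma_v\in W_{e_v+4n}(\rhobar_v)$ for all $v|p$.
\item Put $h_v=e_v-C\lceil e_v/p\rceil$. Suppose that for all $v|p$ the representation $\rhobar_v$ has ramification at most $h_v$, and $\sigma_v\in W_{h_v}(\rhobar_v)$. Then $\rbar$ is modular of weight $\sigma$.
\end{enumerate}
\end{thm}
\begin{proof}
Part (1) follows from Lemma \ref{lem:tamelift} and Proposition \ref{prop:elim}. For (2), write $\sigma_v=\sigma_\lambda$. Theorem \ref{thm:limit}, with $e_0=e_v$ and $a_{j,i}=\lambda_{j,n+1-i}$, gives $\rhobar_v\in\cZ_{\chi(\lambda)}$. Now apply Theorem \ref{thm:geometric}.
\end{proof}

We say that $\sigma_\lambda$ is \emph{compatible} with $\rhobar$ if $\det\rhobar|_{I_K}=\omega((eN+\sum_i\lambda_{j,i})_j)$. This is a condition on the central character of $\sigma_\lambda$. It holds for all weights in $W_h(\rhobar)$ and in $W^?_h(\rhobar)$.

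\begin{cor}\label{cor:tame}
There is a constant $C$, depending only on $n$, such that the following hold whenever all of the $\rhobar_v$ are tame.
\begin{enumerate}
\item If $\rbar$ is modular of weight $\sigma$, then $\sigma_v\in W^?_{e_v+C}(\rhobar_v)$ for all $v|p$.
\item If $\sigma_v\in W^?_{e_v-C}(\rhobar_v)$ for all $v|p$, then $\rbar$ is modular of weight $\sigma$.
\item If $e_v\ge2p/n+C$ for all $v|p$, then $\rbar$ is modular of weight $\sigma$ if and only if each $\sigma_v$ is compatible with $\rhobar_v$.
\end{enumerate}
\end{cor}
\begin{proof}
By Theorems \ref{thm:geometric} and \ref{thm:main}(1) we may argue at one place at a time, so we drop $v$. By Lemma \ref{lem:tame}(1) there is a constant $C_0$ with the following property: if $e_0\le\min(e,2p)$ and $\rhobar$ has a presentation of bounded weight $a$ in $\Delta(e_0,e_0-C_0)$, then the hypotheses of Theorem \ref{thm:limit} hold. Put $e_1=\lceil2(p+1)/n+C_0\rceil$. As $p$ is large, $e_1\le2p$.

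Suppose that $e<e_1$. Taking $e_0=e$, we see that $\rhobar\in\cZ_{\chi(\lambda)}$ for every $\sigma_\lambda\in W^?_{e-C_0}(\rhobar)$. By Lemma \ref{lem:tame}(2) we also have $W_{e+4n}(\rhobar)\subset W^?_{e+O(1)}(\rhobar)$.

Suppose that $e\ge e_1$. By Lemma \ref{lem:tame}(3), every compatible weight lies in $W_e^?(\rhobar)$, which gives (1). Let $\sigma_\lambda$ be any compatible weight, and put $\chi=\chi(\lambda)$. Choose $a$ with entries in $[0,p-1]$ such that $\omega((a_{j,i}+e_1(i-1))_j)=\chi_i\epsbar^{1-i}|_{I_K}$. By Lemma \ref{lem:tame}(3), $\rhobar$ has a presentation of weight $a$ in $\Delta(e_1,e_1-C_0)$. Theorem \ref{thm:limit}, with $e_0=e_1$, gives $\rhobar\in\cZ_\chi$. This proves (2) and (3).
\end{proof}

\begin{rem}
The term $2p/n$ in Corollary \ref{cor:tame}(3) cannot be lowered by more than a constant. Suppose that $f=1$, that $e\le2p$, and that $\rhobar$ is unramified. Take a highest weight $\lambda$ whose coordinates differ by at most $1$ and sum to $p-1-eN$; here we drop the normalisation of $\lambda_n$. It is compatible with $\rhobar$.

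If $\tau(w,\lambda+\nu)$ is trivial and $\nu\in\Delta(e,e+C)$, then the vector $y$ of \eqref{eq:mu} is integral and bounded, with sum $-1$. So it has a coordinate at most $-1$. The corresponding coordinate of $\nu$ exceeds the average of $\nu$ by at least $p(n-1)/n-O(1)$. On $\Delta(e,e+C)$ this excess is at most $(e+C)(n-1)/2$. So this weight can be modular only if $e\ge2p/n-O(1)$.
\end{rem}

\end{document}
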